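\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dd}{\,\mathrm{d}}

\title{Sums of two squares and two cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every sufficiently large integer $n$ is a sum of two squares and two cubes of positive integers. Linnik and Hooley needed three cubes, and later results with two cubes needed further higher powers. We represent $n-2u^3$ by the form $x_1^2+x_2^2+6ux_3^2$ with $u\asymp n^{1/3}$. In this range even an optimal mean square bound for Fourier coefficients gives an error as large as the main term. We gain a factor $\exp(-c(\log n)^{2/3})$ by making $n-2u^3$ divisible by the squares of many primes and exploiting the distribution of the Hecke eigenvalues at these primes. The recently obtained zero-free half-plane for Hecke $L$-functions over $\Q(\sqrt{-3})$ is used once, to find small primes modulo which $4n$ is a cube.
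\end{abstract}
\maketitle

\section{Introduction}
Linnik \cite{Li72} and Hooley \cite{Ho81} proved that all large integers are sums of two squares and three cubes of natural numbers. One expects two cubes to suffice, since the equation
\begin{equation}\label{main}
x_1^2+x_2^2+y_1^3+y_2^3=n
\end{equation}
should have about $n^{2/3}$ solutions in positive integers. However, the reciprocals of the exponents add up to $5/3$, well below the value $2$ at which the circle method stops.

Golubeva \cite{Go}, Wooley \cite{Wo} and Waibel \cite{Wa1} approached \eqref{main} through ternary quadratic forms, at the price of further summands $z_1^{k_1}+\dots+z_s^{k_s}$. Put $\gamma=\prod_j(1-1/k_j)$. The best result known to us is \cite[Theorem~3]{Wa1}. It represents all large $n$ if $\gamma<58/81$ and some $k_j$ is odd, and for $\gamma<28/39$ given the Riemann hypothesis for Dirichlet $L$-functions. This does not cover a single additional fourth power. Assuming the Ramanujan conjecture in weight $3/2$, Wooley \cite{Wo} could take a single fifth power. We remove the additional summands altogether.

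\begin{theorem}\label{thm1}
Every sufficiently large integer $n$ is a sum of two squares and two cubes of positive integers. The number of such representations is $\gg n^{1/3}(\log n)^{-2}$.
\end{theorem}

The proof uses one recent result, the quasi-Riemann hypothesis, which we quote from the preprint \cite{OAI}:
\begin{equation}\label{QRH}
\text{no finite-order Hecke $L$-function over $\Q(\sqrt{-3})$ has a zero with $\Re s>7/8$.}
\end{equation}
We separate it from the rest of the argument. Call a prime $p$ \emph{split for $n$} if the congruence $2x^3\equiv n\bmod p$ has three distinct solutions. The next theorem and its corollary do not depend on \eqref{QRH}.

\begin{theorem}\label{thm2}
Let $n$ be sufficiently large, and suppose that at least $(\log n)^{3/4}$ primes in the interval $((\log n)^4,(\log n)^{30}]$ are split for $n$. Then \eqref{main} has $\gg n^{1/3}(\log n)^{-2}$ solutions in positive integers.
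\end{theorem}

\begin{corollary}\label{cor}
Fix $k\ge1$. Every sufficiently large $n$ is of the form $x_1^2+x_2^2+y_1^3+y_2^3+z^k$ with positive integers $x_i,y_i,z$.
\end{corollary}
\begin{proof}
Take $\lceil(\log n)^{3/4}\rceil$ primes $p\equiv1\bmod3$ in $((\log n)^4,(\log n)^5]$ that do not divide $n$. Modulo each of them, $2x^3+z^k\equiv n$ has $p+O_k(\sqrt p)$ solutions, hence one with $p\nmid x$. The Chinese remainder theorem gives $1\le z\le n^{o(1)}$ such that all these primes are split for $n-z^k$. Now apply Theorem~\ref{thm2} to $n-z^k$.
\end{proof}

\begin{remark}[Relation to earlier work]
Substituting $y_{1,2}=u\pm x_3$ is a device of Linnik \cite{Li43}. The idea of choosing $u$ so that the number to be represented has a large square factor is Golubeva's \cite{Go}; see \cite[\S2]{Wo}. In Section~\ref{sec:u} we distribute the roots of a congruence by the Chinese remainder theorem, as in Hooley \cite{Ho64}.

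Savings from the fact that $|\lambda_f(p)|$ is smaller than $1$ on average go back to \cite{EMS}, and were applied to shifted convolution sums in \cite{Hol}. Logarithmic savings over the Cauchy--Schwarz inequality in spectral sums were obtained from fractional moments in \cite{BB,CCLR}. Proposition~\ref{twist} is a twisted version of bounds for norms of theta series in \cite{Go,Wa2}, and its proof starts from a formula of the type used by Nelson \cite{Ne}.
\end{remark}

\subsection*{Plan of the proof}
Write $D=6u$ and $N=n-2u^3$.
\begin{enumerate}[leftmargin=*]
\item \emph{Algebraic reduction} (Section~\ref{sec:alg}). It suffices to represent $N$ by $x_1^2+x_2^2+Dx_3^2$. Positivity of the cubes leads to $N\asymp D^3$.
\item \emph{Choice of $u$} (Section~\ref{sec:u}). We arrange that $N$ has a square factor slightly \emph{larger} than $u$. The split primes supply enough roots of $2u^3\equiv n$ for this.
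\item \emph{Main term} (Section~\ref{sec:main}). By Siegel's formula it has size about $(N/D)^{1/2}$.
\item \emph{Error term} (Section~\ref{sec:err}). After removing the square factor, Weil's bound for Kloosterman sums gives an optimal $L^2$ bound for the Fourier coefficients. This leads to an error of about $(ND)^{1/4}\asymp(N/D)^{1/2}$, which just fails. A weighted Cauchy--Schwarz inequality then saves a constant factor at each of $(\log n)^{2/3}$ primes.
\end{enumerate}

\section{Notation and tools}\label{sec:not}
Implied constants are absolute, except that they may depend on an arbitrarily small $\varepsilon>0$. As usual $e(x)=e^{2\pi ix}$, $\tau$ is the divisor function, and $r(j)$ counts the representations of $j$ as a sum of two squares.

For $D\ge2$ put
\[
Q=x_1^2+x_2^2+Dx_3^2,\qquad Q^*=Dx_1^2+Dx_2^2+x_3^2 .
\]
Let $R(\nu)$ and $R^*(\nu)$ be the numbers of representations of $\nu$ by $Q$ and $Q^*$, and let $R_\gen(\nu)$ be Siegel's weighted average over the genus of $Q$. The series $\theta=\sum R(\nu)e(\nu z)$ and $\theta_\gen=\sum R_\gen(\nu)e(\nu z)$ are modular forms of weight $3/2$ on $\Gamma_0(4D)$ with the real character $\psi=(\frac{4D}{\cdot})$. Let $S$ be the corresponding space of cusp forms $f=\sum a_f(\nu)e(\nu z)$, with
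\[
\langle f,g\rangle=\int_{\Gamma_0(4D)\backslash\mathbb H}f(z)\overline{g(z)}\,y^{3/2}\,\frac{\dd x\dd y}{y^2}.
\]
For primes $p\nmid2D$ we write $T_p$ for Shimura's operator $T(p^2)$. It acts on coefficients by
\begin{equation}\label{hecke}
(T_pa)(\nu)=a(p^2\nu)+\Big(\frac{-D\nu}p\Big)a(\nu)+p\,a(\nu/p^2).
\end{equation}
We define $T_\ell$ for $(\ell,2D)=1$ by multiplicativity and $\sum_iT_{p^i}Y^i=(1-T_pY+pY^2)^{-1}$. For $Q^*$ the same notation applies, with the determinant $D^2$ in place of $D$ in \eqref{hecke}.

We use the following classical facts; see \cite{Si,Sh,SP,DSP} and the account in \cite[\S\S2--4]{Wa1}.
\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item We have $\theta-\theta_\gen\in S$. The Eisenstein series $\theta_\gen$ is orthogonal to $S$, and $T_p\theta_\gen=(p+1)\theta_\gen$.
\item We have $S=U\oplus U^\perp$, where $U$ is spanned by unary theta series. These have $T_p$-eigenvalues $\pm(p+1)$, and their coefficients vanish outside $\{sj^2:s\mid D,\ j\ge1\}$. The space $U^\perp$ has an orthonormal basis $\cB$ with $T_\ell f=\sqrt\ell\,\lambda_f(\ell)f$. The Shimura lifts of $f\in\cB$ are cusp forms of weight $2$, so $\lambda_f(p)\in[-2,2]$.
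\item (Eichler's commutation relation.) If $p$ does not divide the level of a positive ternary lattice, then $T_p$ maps its theta series to the sum of the theta series of its $p+1$ neighbours at $p$.
\item (The Weil--Sali\'e bound.) Let $\epsilon_d=1$ or $i$ according as $d\equiv1$ or $3\bmod4$. For $4D\mid c$,
\[
K(\nu;c):=\sum_{\substack{d\bmod c\\(d,c)=1}}\psi(d)\,\epsilon_d^3\Big(\frac cd\Big)e\Big(\frac{\nu(d+\bar d)}c\Big)\ll\tau(c)(\nu,c)^{1/2}c^{1/2}.
\]
\end{enumerate}

\begin{lemma}\label{heckebound}
If $\ell\mid k$, $(k,2D)=1$ and $\nu\ge1$, then
\[
|(T_\ell R^*)(\nu)|\le\tau(k)\,R^*(k^2\nu)\sum_{a\mid k,\ a^2\mid\nu}a .
\]
\end{lemma}
\begin{proof}
Write $T_p=\mathsf U+\mathsf X+p\mathsf V$ according to the three terms in \eqref{hecke}. Then $\mathsf{UV}=1$ and $\mathsf{UX}=\mathsf{XV}=0$, so
\[
1-T_pY+pY^2=(1-\mathsf UY)(1-\mathsf XY)(1-p\mathsf VY).
\]
Inverting gives $T_{p^i}=\sum_{i_1+i_2+i_3=i}(p\mathsf V)^{i_1}\mathsf X^{i_2}\mathsf U^{i_3}$. Therefore
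\[
|(T_\ell R^*)(\nu)|\le\sum_{abc=\ell,\ a^2\mid\nu}a\,R^*(c^2\nu/a^2).
\]
Finally $R^*(c^2\nu/a^2)\le R^*(k^2\nu)$, as one sees by multiplying vectors by $ak/c$.
\end{proof}

\section{Algebraic reduction}\label{sec:alg}
From now on $n$ is large, $u$ is an integer, and
\[
\cL=\log n,\qquad I=\big[(n/7)^{1/3},(n/3)^{1/3}\big],\qquad D=6u,\qquad N=n-2u^3 .
\]
For $u\in I$ we have $D\asymp n^{1/3}$ and $N\asymp n$.

\begin{lemma}\label{reduce}
If $u\in I$, then \eqref{main} has at least $\frac14R(N)-O(n^\varepsilon)$ solutions in positive integers.
\end{lemma}
\begin{proof}
We have $(u+x_3)^3+(u-x_3)^3=2u^3+Dx_3^2$. If $Q(x_1,x_2,x_3)=N$, then $6ux_3^2\le n-2u^3\le5u^3$, so both cubes are positive. The representations with $x_1x_2=0$ are representations by a positive binary form, and there are $O(n^\varepsilon)$ of them.
\end{proof}

\begin{lemma}\label{local}
There is a class $u_0\bmod12$ such that, for all $u\equiv u_0\bmod12$, we have $4\nmid u$ and $3\nmid uN$, and the congruence $Q(1,x_2,x_3)\equiv N\bmod8$ is soluble.
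\end{lemma}
\begin{proof}
\emph{The prime $3$.} At least one of the classes $u\equiv1,2\bmod3$ gives $3\nmid N$.

\emph{The prime $2$.} The value of $2u^3+6ux_3^2\bmod8$ depends on $u$ only modulo $4$. For $(u,x_3)=(2,0),(1,0),(2,1),(3,0)$ it is $0,2,4,6$. Adding $1+x_2^2$ with $x_2\in\{0,1\}$ gives every class modulo $8$.
\end{proof}

\section{A large square factor}\label{sec:u}
In Sections~\ref{sec:u}--\ref{sec:err} we assume the hypothesis of Theorem~\ref{thm2}. By the theorems of Page and Hecke \cite[Ch.~11]{MV},
\begin{equation}\label{page}
L(1,\chi)\gg\cL^{-1}
\end{equation}
for all primitive quadratic characters of conductor at most $n^2$, with at most one exception. Let $q_0$ be the conductor of the exception, or $q_0=1$ if there is none. Put
\[
J_0=\lceil\cL^{2/3}\rceil,\qquad J_1=\lceil\cL^{3/4}\rceil,\qquad w=\exp(\cL^{1/2}).
\]
Choose $J_0+1$ distinct primes $\equiv2\bmod3$ in $(\cL^3,\cL^4]$ that do not divide $nq_0$. Call one of them $\varpi$, and let $m_0$ be the product of the others. Let $m_1$ be a product of $J_1$ distinct primes in $(\cL^4,\cL^{30}]$ that are split for $n$. Split primes do not divide $6n$. We record that
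\begin{equation}\label{sizes}
\cL^{1/2}=o(J_0),\qquad J_0+\log(\varpi m_0)=o(J_1),\qquad m_0m_1=n^{o(1)}.
\end{equation}

\begin{proposition}\label{choice}
There are a prime $m_2$ and an integer $u\in I$ with $u\equiv u_0\bmod12$ such that
\begin{enumerate}[label=(\alph*)]
\item $n^{1/6}e^{J_0}\le m_1m_2\le2n^{1/6}e^{J_0}$;
\item $\varpi\,\|\,N$, $m_2^2\mid N$, and $p^2\,\|\,N$ for every prime $p\mid m_0m_1$;
\item $u$ has no prime factor $p>3$ with $p\le w$ or $p\mid n$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{The set to be sieved.} Let $m_2$ run over the primes $\equiv2\bmod3$ that satisfy (a) and do not divide $n$. Put $M=12(\varpi m_0m_1m_2)^2$. Let $\cA$ be the set of $u\in\Z$ with
\[
u\equiv u_0\bmod12,\qquad 2u^3\equiv n-\varpi\bmod\varpi^2,\qquad 2u^3\equiv n\bmod(m_0m_1m_2)^2 .
\]
By Hensel's lemma, $\cA$ consists of $3^{J_1}$ classes modulo $M$. By (a) and \eqref{sizes},
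\begin{equation}\label{ratio}
1>|I|/M\asymp(\varpi m_0)^{-2}e^{-2J_0}=e^{-o(J_1)}.
\end{equation}

Let $\cP$ be the set of primes $p>3$, $p\ne\varpi$, with $p\le w$ or $p\mid n$. It does not depend on $m_2$ and does not contain $m_2$. Say that $u$ is \emph{bad at} $p\in\cP$ if either $p\mid m_0m_1$ and $p^3\mid N$, or $p\nmid m_0m_1$ and $p\mid u$. All elements of $\cA$ are coprime to $\varpi m_0m_1$. So we need an element of $\cA\cap I$ that is bad at no prime of $\cP$.

For a product $k$ of distinct primes from $\cP$, let $\cA_k$ be the set of $u\in\cA$ that are bad at all $p\mid k$. It consists of $3^{J_1}$ classes modulo $Mk$. Let $\kappa$ be the least odd integer exceeding $10\log\cL$. We only consider $k$ with at most $\kappa$ prime factors. The number of these is at most $(w+\cL)^\kappa=e^{o(J_1)}$.

\emph{Exponential sums.} The Erd\H os--Tur\'an inequality gives
\begin{equation}\label{ET}
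\frac{\#(\cA_k\cap I)}{3^{J_1}}=\frac{|I|}{Mk}+O(\Delta_k),\qquad
\Delta_k=e^{-J_1}+\sum_{1\le h\le e^{J_1}}\frac{|S_k(h)|}h,
\end{equation}
where $S_k(h)$ is the mean of $e(hu/(Mk))$ over the classes in $\cA_k$. By the Chinese remainder theorem this mean is a product of local means. Keeping only some of them, we get
\[
|S_k(h)|\le\prod_{p\mid m_1,\ p\nmid hk}\bigg|\frac13\sum_{\substack{\rho\bmod p^2\\ 2\rho^3\equiv n\bmod p^2}}e\Big(\frac{hb_p\overline{m_2}^{\,2}\rho}{p^2}\Big)\bigg|,
\]
where $b_p$ is a unit modulo $p^2$ that does not depend on $m_2$.

\emph{Averaging over $m_2$.} The three roots $\rho$ are incongruent modulo $p$. Also, for $p\nmid b$, the sum of $e(bx^2/p^2)$ over the units $x\bmod p^2$ vanishes. Hence each factor has mean square exactly $1/3$ as $m_2$ runs over the units modulo $p^2$. Since $m_1=n^{o(1)}$, the Brun--Titchmarsh inequality shows that each reduced class modulo $m_1^2$ contains a proportion $O(1/\varphi(m_1^2))$ of our primes $m_2$.

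At most $\kappa+J_1/\log\cL=o(J_1)$ prime factors of $m_1$ divide $hk$. So the mean of $|S_k(h)|$ over $m_2$ is $\ll3^{-J_1/2+o(J_1)}\ll e^{-J_1/2}$. Summing over $h$ and $k$, we can fix $m_2$ such that
\[
\sum_k\Delta_k\le e^{-J_1/3}.
\]

\emph{The sieve.} We have $\sigma:=\sum_{p\in\cP}1/p\le\log\cL$. Hence, for the $k$ under consideration,
\[
\sum_k\frac{\mu(k)}k\ge\prod_{p\in\cP}\Big(1-\frac1p\Big)-\frac{\sigma^{\kappa+1}}{(\kappa+1)!}\ge\cL^{-2}-\Big(\frac e{10}\Big)^{\kappa+1}\ge\frac12\cL^{-2}.
\]
As $\kappa$ is odd, Bonferroni's inequality and \eqref{ET} show that the number of suitable $u$ is at least
\[
\sum_k\mu(k)\,\#(\cA_k\cap I)\ge3^{J_1}\Big(\frac{|I|}{2M\cL^2}-O(e^{-J_1/3})\Big).
\]
This is positive by \eqref{ratio}.
\end{proof}

We fix $u$ and $m_2$ as in Proposition~\ref{choice}. Since $(u,N)=(u,n)$, part (c) and Lemma~\ref{local} imply
\begin{equation}\label{Dprops}
(D,N)\mid4,\qquad 5\nmid D,\qquad \tau(D)\ll2^{\cL/\log w}=e^{o(J_0)}.
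\end{equation}
In particular $\varpi m_0m_1m_2$ is coprime to $2D$.

\section{The main term}\label{sec:main}
\begin{proposition}\label{mainterm}
$R_\gen(N)\gg n^{1/3}\cL^{-2}$.
\end{proposition}
\begin{proof}
Siegel's formula \cite{Si} reads $R_\gen(N)=2\pi(N/D)^{1/2}\prod_p\sigma_p$, with the local densities $\sigma_p$.

\emph{Primes dividing $2DN$.} Lemma~\ref{local} and Hensel's lemma give $\sigma_2\gg1$. An odd prime $p\mid DN$ divides only one of $D$ and $N$. The number of non-singular solutions of $Q\equiv N\bmod p$ is $p(p\pm1)$ if $p\mid D$, and $p^2-1$ if $p\mid N$. In both cases $\sigma_p\ge1-1/p$.

\emph{The other primes.} Here $\sigma_p=1+\chi(p)/p$, where $\chi$ is the primitive character of $\Q(\sqrt{-DN})$. Its conductor is at most $4DN\le n^2$, and it is divisible by $\varpi$ because $\varpi\,\|\,DN$. Since $\varpi\nmid q_0$, the bound \eqref{page} applies. Altogether
\[
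\prod_p\sigma_p\gg L(1,\chi)\prod_{p\mid DN}\Big(1-\frac1p\Big)^2\gg\cL^{-1}(\log\cL)^{-2}.\qedhere
\]
\end{proof}

\section{The error term}\label{sec:err}
\begin{proposition}\label{errorprop}
$R(N)-R_\gen(N)\ll n^{1/3}e^{-J_0/25}$.
\end{proposition}

For $f\in\cB$ put $c_f=\langle\theta,f\rangle$. Since $\varpi\,\|\,N$ and $\varpi\nmid D$, the forms in $U$ have vanishing $N$-th coefficient. So (F1) and (F2) give
\begin{equation}\label{spectral}
R(N)-R_\gen(N)=\sum_{f\in\cB}c_f\,a_f(N).
\end{equation}
We estimate a second moment of $a_f$ in Step~1 and a twisted second moment of $c_f$ in Step~2. They are combined in Step~3.

\subsection*{Step 1: Kloosterman sums and the Fourier coefficients}
The next lemma is standard. We give the proof because we cannot afford a factor $n^\varepsilon$.

\begin{lemma}\label{meansquare}
For $\nu\ge1$,
\[
\sum_{f\in\cB}|a_f(\nu)|^2\ll\nu^{1/2}\bigg(1+\frac{\nu^{1/2}}D\,(\nu,D)^{1/2}\,\tau(D)\log(2\nu)\prod_{p\mid\nu}\big(1-p^{-1/2}\big)^{-2}\bigg).
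\]
\end{lemma}
\begin{proof}
\emph{A Poincar\'e series.} Fix a smooth non-zero $\phi\ge0$ supported in $[1,2]$, and put $\Phi(z)=\phi(\nu y)e(\nu x)$. Let $P$ be the Poincar\'e series formed from $\Phi$ for $\Gamma_0(4D)$, with weight $3/2$ and character $\psi$. Unfolding gives $\langle f,P\rangle=C_1\nu^{-1/2}a_f(\nu)$ and
\[
\langle P,P\rangle=C_2\nu^{-1/2}+\sum_{c>0,\ 4D\mid c}K(\nu;c)\int_0^\infty\!\!\int_\R(cz)^{-3/2}\,\Phi\Big(\frac{-1}{c^2z}\Big)\overline{\Phi(z)}\,y^{-1/2}\dd x\dd y,
\]
where $C_1,C_2>0$ depend only on $\phi$. The integrand vanishes unless $1\le\nu y\le2$ and $\frac12\le|cz|^2\le2$. So the integral is $O(c^{-1}\nu^{-1/2})$, and it is zero for $c>2\nu$. Bessel's inequality now yields
\[
\sum_{f\in\cB}|a_f(\nu)|^2\ll\nu^{1/2}\bigg(1+\sum_{c\le2\nu,\ 4D\mid c}\frac{|K(\nu;c)|}c\bigg).
\]

\emph{The sum over $c$.} Insert (F4), write $c=4Dc'$, and use, for $X=\nu/D\ge1$,
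\[
\sum_{c'\le X}\frac{\tau(c')(\nu,c')^{1/2}}{c'^{1/2}}\le\sum_{d\mid\nu}\tau(d)\sum_{c''\le X/d}\frac{\tau(c'')}{c''^{1/2}}\ll X^{1/2}\log(2X)\sum_{d\mid\nu}\frac{\tau(d)}{d^{1/2}}.\qedhere
\]
\end{proof}

\subsection*{Step 2: the Hecke eigenvalues, weighted by the theta series}
Put $\varrho_f=36-5\lambda_f(5)^2$, so that $16\le\varrho_f\le36$.

\begin{proposition}\label{twist}
For $\ell\le D^{1/20}$ with $(\ell,10D)=1$,
\[
\sum_{f\in\cB}\varrho_f|c_f|^2\lambda_f(\ell)\ll\ell^{-1/3}D^{1/2}\tau(D)^2\log D .
\]
\end{proposition}
\begin{proof}
By (F1) and (F2), the operator $36-T_5^2=31-T_{25}$ annihilates $\theta_\gen$ and $U$. It multiplies $f\in\cB$ by $\varrho_f$. Hence, with $k=25\ell$,
\[
F:=31T_\ell\theta-T_k\theta=\sqrt\ell\sum_{f\in\cB}\varrho_fc_f\lambda_f(\ell)f
\]
is a cusp form, and it is enough to prove
\begin{equation}\label{goal}
\langle F,\theta\rangle\ll k^\varepsilon D^{1/2}\tau(D)^2\log D .
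\end{equation}

\emph{A partition of unity.} For a plane lattice of covolume $1$, the series $\vartheta(s)=\sum_ve^{-\pi s|v|^2}$ satisfies $\vartheta(1/s)=s\vartheta(s)$. Differentiating at $s=1$ gives $\sum_{v\ne0}h(|v|^2)=1$, where $h(s)=(2\pi s-1)e^{-\pi s}$. We apply this to $y^{-1/2}(\Z z+\Z)$ and obtain
\begin{equation}\label{unity}
\sum_{g\in\Gamma_\infty\backslash\SL_2(\Z)}H(\Im gz)=1,\qquad H(y)=2\sum_{j\ge1}h(j^2/y).
\end{equation}
Here $\Gamma_\infty$ is the stabiliser of $\infty$. Since $\int_\R h(x^2)\dd x=0$, Poisson summation shows that $H$ is bounded for $y\ge1$. Thus $H(y)\ll e^{-1/y}$ for all $y>0$.

For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\Z)$ write
\[
(cz+d)^{-3/2}F(gz)=\sum_{\nu\ge1}F_g(\nu)\,e\Big(\frac{\nu z}{4D}\Big),
\]
and define $\theta_g(\nu)$ for $\nu\ge0$ in the same way. The sum of $(F\bar\theta y^{3/2})(gz)$ over $g\in\Gamma_0(4D)\backslash\SL_2(\Z)$ is invariant under $\SL_2(\Z)$ and decays rapidly at the cusp. Its integral over $\SL_2(\Z)\backslash\mathbb H$ is $\langle F,\theta\rangle$. We insert \eqref{unity}, unfold, and replace the integral over $0\le x\le1$ by the mean over $0\le x\le4D$. This gives
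\begin{equation}\label{unfold}
\begin{split}
\langle F,\theta\rangle&=\sum_g\sum_{\nu\ge1}F_g(\nu)\overline{\theta_g(\nu)}\int_0^\infty H(y)e^{-\pi\nu y/D}y^{-1/2}\dd y\\
&\ll D^{1/2}\sum_g\sum_{\nu\ge1}|F_g(\nu)\theta_g(\nu)|\,\nu^{-1/2}e^{-\sqrt{\nu/D}}.
\end{split}
\end{equation}

\emph{Expansions at the cusps.} Let $\Lambda\subset\Q^3$ be a lattice in the genus of $(\Z^3,Q)$. Let $\Lambda^*$ be its dual for $B(x,v)=Q(x+v)-Q(x)-Q(v)$, so that $\Lambda^*/\Lambda\cong(\Z/2)^2\times\Z/2D$. For $c>0$, the transformation formula for theta series (see \cite[\S3]{Wa2}) states that $(cz+d)^{-3/2}\theta_\Lambda(gz)=\sum_{v\in\Lambda^*}\alpha(v)e(Q(v)z)$, where
\[
|\alpha(v)|^2=\frac1{8Dc^3}\bigg|\sum_{x\in\Lambda/c\Lambda}e\Big(\frac{aQ(x)+B(x,v)}c\Big)\bigg|^2 .
\]
By differencing, the squared Gauss sum is at most $c^3$ times the order of the $c$-torsion of $\Lambda^*/\Lambda$. Hence $|\alpha(v)|^2\le(c,D)/D$. This also holds for $c=0$.

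The relation of being $p$-neighbours defines a $(p+1)$-regular graph. If $A$ is its adjacency operator, then the non-backtracking walks have the generating series $(1-Y^2)(1-AY+pY^2)^{-1}$. So, by (F3), $T_{p^i}$ sums theta series over the endpoints of the non-backtracking walks of lengths $i,i-2,\dots$. In particular, $T_\ell\theta=\sum\theta_\Lambda$ over a finite list of lattices in the genus, with all coefficients equal to $1$.

The dual of $\Z^3$, with the form $4DQ$, is isometric to $Q^*$, and duality preserves the neighbour relation at $p\nmid2D$. By (F3) again, the number of pairs $(\Lambda,v)$ with $\Lambda$ in the list, $v\in\Lambda^*$ and $4DQ(v)=\nu$ is $(T_\ell R^*)(\nu)$. The same holds with $k$ in place of $\ell$. Lemma~\ref{heckebound} therefore gives
\[
|F_g(\nu)\theta_g(\nu)|\ll\frac{(c,D)}D\,\tau(k)R^*(\nu)R^*(k^2\nu)\sum_{q\mid k,\ q^2\mid\nu}q .
\]
For $\delta\mid D$, the number of cosets $g$ with $\delta\mid c$ is $[\Gamma_0(\delta):\Gamma_0(4D)]\ll D\tau(D)/\delta$. Hence $\sum_g(c,D)/D\ll\tau(D)^2$. By \eqref{unfold}, the bound \eqref{goal} will follow from
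\begin{equation}\label{count}
\sum_{q\mid k}q\sum_{\nu\ge1,\ q^2\mid\nu}R^*(\nu)R^*(k^2\nu)\,\nu^{-1/2}e^{-\sqrt{\nu/D}}\ll k^\varepsilon\log D .
\end{equation}

\emph{Counting.} Write $\nu=x^2+Dj$ and $k^2\nu=x'^2+Dj'$ with $j,j'\ge0$. Each such quadruple carries the weight $r(j)r(j')$, and
\begin{equation}\label{factor}
(x'-kx)(x'+kx)=D(k^2j-j').
\end{equation}
There are three cases.
\begin{itemize}[leftmargin=*]
\item Let $j=j'=0$. Then $x'=\pm kx$, $x\neq0$ and $q\mid x$. The contribution to \eqref{count} is $\ll\tau(k)\log D$.
\item Let $j'=k^2j>0$. Then $x'=\pm kx$ and $\nu\ge D$. As $q$ is odd, the condition $q^2\mid x^2+Dj$ confines $x$ to at most $\tau(q)q$ classes modulo $q^2$. Also $q^2\ll D^{1/2}$ and $\sqrt{\nu/D}\ge\frac12(|x|D^{-1/2}+\sqrt j)$. The contribution is
\[
\ll\sum_{q\mid k}\tau(q)\sum_{j\ge1}r(j)r(k^2j)e^{-\sqrt j/2}\ll k^\varepsilon .
\]
\item Let $j'\ne k^2j$. Then $j+j'\ge1$ and $\nu\ge D(j+j')/(2k^2)$. For given $j,j'$, equation \eqref{factor} has $O((D(j+j'))^\varepsilon)$ solutions. Since $\sum_{q\mid k}q\le k^2$, the contribution is
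\[
\ll k^3D^{-1/2}\sum_{j+j'\ge1}(D(j+j'))^{2\varepsilon}e^{-\sqrt{j+j'}/(2k)}\ll k^7D^{-1/2+3\varepsilon}\ll1 .
\]
\end{itemize}
This proves \eqref{count}.
\end{proof}

\subsection*{Step 3: a weighted Cauchy--Schwarz inequality}
\begin{proof}[Proof of Proposition~\ref{errorprop}]
\emph{Removing the square factor.} Write $N=t(m_0m_1m_2^i)^2$ with $m_2^2\nmid t$. By Proposition~\ref{choice} we have $(t,m_0m_1)=1$ and $1\le i\le3$. For $p\mid m_0m_1$ put
\[
\beta_f(p)=\lambda_f(p)-\Big(\frac{-Dt}p\Big)p^{-1/2},
\]
so that $\beta_f(p)^2\le5$, and extend $\beta_f$ multiplicatively to the divisors $d$ of $m_0m_1$. From \eqref{hecke} and $|\lambda_f(m_2)|\le2$ we obtain
\begin{equation}\label{extract}
a_f(td^2)=d^{1/2}\beta_f(d)a_f(t),\qquad |a_f(N)|\ll(N/t)^{1/4}|\beta_f(m_0m_1)a_f(t)| .
\end{equation}
We insert this in \eqref{spectral} and apply Cauchy--Schwarz. This gives
\begin{equation}\label{CS}
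|R(N)-R_\gen(N)|^2\ll(N/t)^{1/2}\,\Sigma_1\Sigma_2,
\end{equation}
where
\[
\Sigma_1=\sum_{f\in\cB}|a_f(t)|^2\prod_{p\mid m_0}\frac{1+\beta_f(p)^2}2,\qquad
\Sigma_2=\sum_{f\in\cB}|c_f|^2\beta_f(m_1)^2\prod_{p\mid m_0}\frac{2\beta_f(p)^2}{1+\beta_f(p)^2}.
\]

\emph{The sum $\Sigma_1$.} Expanding the product and using \eqref{extract},
\[
\Sigma_1=2^{-J_0}\sum_{d\mid m_0}\frac1d\sum_{f\in\cB}|a_f(td^2)|^2 .
\]
Let $\nu=td^2$. Then $\nu\le N/(m_1m_2)^2$, so $\nu^{1/2}/D\ll e^{-J_0}$ by Proposition~\ref{choice}(a). The other factors in the second term of Lemma~\ref{meansquare} are $e^{o(J_0)}$. This follows from \eqref{Dprops} and $\sum_{p\mid\nu}p^{-1/2}\ll\cL^{1/2}$. So the inner sum is $O(t^{1/2}d)$ with an absolute constant, and
\begin{equation}\label{S1}
\Sigma_1\ll t^{1/2}.
\end{equation}

\emph{The sum $\Sigma_2$.} For $0\le s\le5$,
\[
0\le\frac{2s}{1+s}=1+\frac{s-1}2-\frac{(s-1)^2}{2(1+s)}\le1+\frac{s-1}2-\frac{(s-1)^2}{12}=:G(s).
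\]
Since $\varrho_f\ge1$, it follows that
\[
\Sigma_2\le\sum_{f\in\cB}\varrho_f|c_f|^2\prod_{p\mid m_1}\beta_f(p)^2\prod_{p\mid m_0}G\big(\beta_f(p)^2\big).
\]
The factor at $p$ is a polynomial of degree at most $4$ in $\lambda_f(p)$. So it equals $\sum_{j=0}^4b_{p,j}\lambda_f(p^j)$, with bounded coefficients that do not depend on $f$. The Hecke relations
\[
\lambda_f(p)^2-1=\lambda_f(p^2),\qquad \lambda_f(p^2)^2=1+\lambda_f(p^2)+\lambda_f(p^4)
\]
show that
\[
b_{p,0}=1+O(p^{-1/2})\quad(p\mid m_1),\qquad b_{p,0}=\tfrac{11}{12}+O(p^{-1/2})\quad(p\mid m_0).
\]
We multiply out and apply Proposition~\ref{twist} to every $\ell\mid(m_0m_1)^4$, which is allowed by \eqref{sizes}. There are fewer than $\cL$ primes $p\mid m_0m_1$, and all exceed $\cL^3$. Hence
\begin{equation}\label{S2}
\Sigma_2\ll D^{1/2}\tau(D)^2\cL\prod_{p\mid m_0m_1}\big(b_{p,0}+O(p^{-1/3})\big)\ll D^{1/2}\Big(\frac{11}{12}\Big)^{J_0}e^{o(J_0)}.
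\end{equation}

\emph{Conclusion.} By \eqref{CS}, \eqref{S1} and \eqref{S2},
\[
R(N)-R_\gen(N)\ll(ND)^{1/4}(11/12)^{J_0/2}e^{o(J_0)}.
\]
It remains to note that $(ND)^{1/4}\asymp n^{1/3}$ and $\frac12\log\frac{12}{11}>\frac1{25}$.
\end{proof}

\section{Proofs of Theorems~\ref{thm1} and~\ref{thm2}}
\begin{proof}[Proof of Theorem~\ref{thm2}]
Choose $u$ by Proposition~\ref{choice}. Propositions~\ref{mainterm} and~\ref{errorprop} give $R(N)\gg n^{1/3}\cL^{-2}$. The claim follows from Lemma~\ref{reduce}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
We check that every large $n$ satisfies the hypothesis of Theorem~\ref{thm2}. The cubic residue symbol $\xi(\mathfrak a)=(\frac{4n}{\mathfrak a})_3$ is a Hecke character of $\Q(\sqrt{-3})$, of order dividing $3$, to a modulus of norm $O(n^2)$. The explicit formula \cite[Ch.~5]{IK} and \eqref{QRH} give, for $j=0,1,2$,
\[
\sum_{\mathrm N\mathfrak p\le X,\ \mathfrak p\nmid6n}\xi^j(\mathfrak p)\log\mathrm N\mathfrak p=\delta_jX+O\big(X^{7/8}\log^2(nX)\big).
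\]
Here $\delta_j=1$ if $\xi^j$ is principal, and $\delta_j=0$ otherwise. For $X=\cL^{30}$ the error is $o(X)$.

Summing over $j$, we find $\gg X/\log X$ prime ideals $\mathfrak p\nmid 6n$ with $\mathrm N\mathfrak p\le X$ and $\xi(\mathfrak p)=1$. All but $O(X^{1/2})$ of them have prime norm $p>\cL^4$. Such a prime satisfies $p\equiv1\bmod3$, and $4n$ is a non-zero cube modulo $p$. So $(2x)^3\equiv4n\bmod p$ has three solutions, and $p$ is split for $n$.
\end{proof}

\section{Remarks on further improvements}
\begin{enumerate}[leftmargin=*]
\item \emph{The zero-free region.} The exponent $30$ in Theorem~\ref{thm2} may be replaced by any larger constant, with the same proof. So any fixed zero-free half-plane $\Re s>1-\delta$ for the $L$-functions of the characters $\xi^j$ would serve in place of \eqref{QRH}. We do not know how to find the split primes for every $n$ from the classical zero-free regions.
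\item \emph{The asymptotic formula (open).} All the solutions found here share one value of $y_1+y_2$. This is why we obtain about $n^{1/3}$ of the expected $n^{2/3}$ solutions. For a typical $u$, the number $n-2u^3$ should have no large square factor, and then our argument does not apply.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{BB} V. Blomer and F. Brumley, \emph{Simultaneous equidistribution of toric periods and fractional moments of $L$-functions}, J. Eur. Math. Soc. 26 (2024).
\bibitem{CCLR} D. Chatzakos, G. Cherubini, S. Lester and M. S. Risager, \emph{The hyperbolic circle problem over Heegner points}, preprint (2025).
\bibitem{DSP} W. Duke and R. Schulze-Pillot, \emph{Representation of integers by positive ternary quadratic forms and equidistribution of lattice points on ellipsoids}, Invent. Math. 99 (1990).
\bibitem{EMS} P. D. T. A. Elliott, C. J. Moreno and F. Shahidi, \emph{On the absolute value of Ramanujan's $\tau$-function}, Math. Ann. 266 (1984).
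\bibitem{Go} E. P. Golubeva, \emph{A bound for the representability of large numbers by ternary forms, and nonhomogeneous Waring equations}, Zap. Nauchn. Sem. POMI 357 (2008).
\bibitem{Hol} R. Holowinsky, \emph{A sieve method for shifted convolution sums}, Duke Math. J. 146 (2009).
\bibitem{Ho64} C. Hooley, \emph{On the distribution of the roots of polynomial congruences}, Mathematika 11 (1964).
\bibitem{Ho81} C. Hooley, \emph{On Waring's problem for two squares and three cubes}, J. Reine Angew. Math. 328 (1981).
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem{Li43} Yu. V. Linnik, \emph{On the representation of large numbers as sums of seven cubes}, Mat. Sbornik 12 (1943).
\bibitem{Li72} Yu. V. Linnik, \emph{Additive problems involving squares, cubes and almost primes}, Acta Arith. 21 (1972).
\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{Multiplicative Number Theory I}, Cambridge Univ. Press, 2007.
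\bibitem{Ne} P. D. Nelson, \emph{Evaluating modular forms on Shimura curves}, Math. Comp. 84 (2015).
\bibitem{OAI} OpenAI, \emph{The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\Re s>7/8$}, preprint, 30 September 2026, \texttt{github.com/openai/math}.
\bibitem{SP} R. Schulze-Pillot, \emph{Thetareihen positiv definiter quadratischer Formen}, Invent. Math. 75 (1984).
\bibitem{Sh} G. Shimura, \emph{On modular forms of half integral weight}, Ann. of Math. 97 (1973).
\bibitem{Si} C. L. Siegel, \emph{\"Uber die analytische Theorie der quadratischen Formen}, Ann. of Math. 36 (1935).
\bibitem{Wa1} F. Waibel, \emph{Fourier coefficients of half-integral weight cusp forms and Waring's problem}, Ramanujan J. 47 (2018); arXiv:1706.09320.
\bibitem{Wa2} F. Waibel, \emph{Uniform bounds for norms of theta series and arithmetic applications}, arXiv:2012.04311.
\bibitem{Wo} T. D. Wooley, \emph{On Waring's problem: some consequences of Golubeva's method}, J. London Math. Soc. 88 (2013); arXiv:1212.6873.
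\end{thebibliography}
\end{document}
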